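\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Span}{span}

\title[Crude finite representability and QWEP]{Crude finite representability and QWEP for real and complex von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kirchberg's property QWEP for a von Neumann algebra $M$ is known to be detected by the almost isometric local structure of $M_*$. We show that the isomorphic local structure already detects it: if the finite dimensional subspaces of $M_*$ embed in the trace class with uniformly bounded distortion, then $M$ is QWEP. This solves a problem communicated by Ozawa to Blecher and Russell. The same holds for $L_p(M)$ and the Schatten class $S_p$, for every $0<p<\infty$ other than $2$. In the final section we treat real algebras. There we remove the operator space hypotheses from the finite representability theorem of Blecher and Russell, and show that QWEP is a Banach space isomorphism invariant of real and complex C$^*$-algebras.
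\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A C$^*$-algebra is QWEP if it is a quotient of a C$^*$-algebra with the weak expectation property. Kirchberg \cite{Kir} showed that the Connes embedding problem is equivalent to the conjecture that all C$^*$-algebras are QWEP, and this conjecture is now known to fail \cite{MIP}. He also found that the property can be read off from Banach space geometry. A complex von Neumann algebra $M$ is QWEP if and only if $M_*$ is finitely representable in the trace class $S_1$, and if and only if $M$ is isometric to a quotient of some $B(H)$. See \cite[Corollary 5.3]{Oz} and \cite[Chapter 15]{P}, and \cite{EJR} for the operator space version. The proofs rest on the positivity of unital contractions and on Jordan multiplicative domains, and neither tool is available once a distortion larger than $1$ is allowed.

Blecher and Russell \cite{BR} established the real forms of the Kirchberg conjectures. Their Theorem 12.3 says that a real von Neumann algebra is QWEP if and only if its predual is \emph{completely} finitely representable in the real trace class. The remark following that theorem leaves two questions open. The first is whether `completely' can be dropped; the complex argument breaks down because the multiplicative domain theorem for positive maps is false over $\bR$. The second is a problem about complex algebras, which they learned from Ozawa: does QWEP follow if the dual is finitely representable only up to some fixed constant $C>1$? They point out that the second question bears on the first, since complexifying costs a constant.

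We answer both questions affirmatively, and do the same for the whole $L_p$ scale.

\begin{theorem*}
A real or complex von Neumann algebra $M$ is QWEP if and only if $M_*$ is crudely finitely representable in the trace class, and if and only if there is a bounded linear surjection from some $B(H)$ onto $M$. If $M$ is complex and $0<p<\infty$, $p\neq 2$, these are also equivalent to $L_p(M)$ being crudely finitely representable in $S_p$.
\end{theorem*}

Thus the best constant of finite representability is always $1$ or $\infty$. The range of $p$ is optimal: $L_2(M)$ is a Hilbert space, and every Banach space is finitely representable in the compact operators. Fuller statements are in Theorems \ref{main} and \ref{real}. The closest recent result that we know is that of Gao, Huang and Zhu \cite{GHZ}: if $1\le p<2$ and $L_p(M)$ is isomorphic to a subspace of $L_p(N)$ with $N$ injective, then $M$ is injective. That theorem concerns a global embedding and a different property, and we do not use it.

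Section \ref{walk} contains the main step. We evaluate an embedding on long random products of unitaries, and find a position in the product at which the choice of unitary hardly matters. This is a finite form of the martingale convergence behind Furstenberg's Poisson boundary. It produces a linear map having constant modulus on the unitary group. In Section \ref{cp} a theorem of Goldstein turns this into a completely positive map, and ideas from Popa's local quantization and intertwining arguments \cite{Po1,Po2} then give a QWEP corner. Section \ref{dens} is a change of density in the manner of Maurey, based on \cite{PR}, which handles the exponents $\le 1$. Section \ref{fr} proves the complex theorem. Section \ref{rk} deals with real algebras and the Kirchberg conjectures.

We close this section with notation and background. Scalars are complex until Section \ref{rk}, and sesquilinear maps are conjugate linear in the first variable. We write $S_p$ for the Schatten class on $\ell_2$, and $L_p(M)$ for Haagerup's $L_p$ space, with its functional $\tr$ on $L_1(M)$ (see \cite{PX}). For semifinite $M$ this is isometric to the usual tracial space. These spaces are uniformly convex for $1<p<\infty$. A (quasi-)Banach space $X$ is \emph{crudely finitely representable} in $Y$ if there is a constant $C$ such that each finite dimensional $E\subseteq X$ admits a linear $T:E\to Y$ with
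$$\|x\|\le\|Tx\|\le C\|x\|,\qquad x\in E.$$
It is \emph{finitely representable} in $Y$ if every $C>1$ works. The symbols $\varepsilon_i$ denote independent random signs.

QWEP passes to quotients, corners, $\ell_\infty$-products and commutants, and to ranges of conditional expectations, normal or not. A C$^*$-algebra is QWEP if and only if its bidual is. See \cite[Proposition 4.1]{Oz}. We use these facts without comment.

Let $N$ be a von Neumann algebra and $\cU$ an ultrafilter. The dual $\cN$ of $(N_*)_{\cU}$ is a von Neumann algebra containing the C$^*$-ultrapower $N_{\cU}$ as a weak* dense $*$-subalgebra. Raynaud's theorem gives isometric identifications $L_p(N)_{\cU}=L_p(\cN)$ for $0<p<\infty$, which respect adjoints and products (see \cite{Ray} and \cite[Section 1]{RX}). If $N=B(\ell_2)$ then $N_{\cU}$ is a quotient of an injective algebra, so $\cN$ is QWEP.

\section{Random products of unitaries}\label{walk}

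In this section and the next, $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$. For $x\in M$ let $\rk(x)$ be the trace of the right (equivalently, left) support of $x$. H\"older's inequality gives
\begin{equation}\label{hold}
\|x\|_p\le \rk(x)^{1/p-1/2}\,\|x\|_2,\qquad 0<p\le 2 .
\end{equation}
All of our hypotheses will be reduced to the following one.

\begin{definition}\label{defP}
We say that $(M,\tau)$ has {\em property (P)} if there are $2<m<\infty$, $0<\delta\le\frac12$ and $C_0<\infty$ such that for every finite dimensional subspace $E\subseteq M$ there exist a closed subspace $V\subseteq S_m$ and a sesquilinear form $b$ on $E\times V$ satisfying:
\begin{itemize}
\item[{\rm (P1)}] $|b(x,z)|\le C_0\,\rk(x)^{\delta}\,\|x\|_2\,\|z\|_m$ for $x\in E$, $z\in V$.
\item[{\rm (P2)}] For each unitary $u\in E$ there is $z\in V$ with $\|z\|_m\le1$ and $|b(u,z)|\ge 1$.
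\end{itemize}
\end{definition}

For the rest of this section we assume (P), and put $r=m/2>1$. Let $(\Omega,\nu)$ be a finite probability space and $Z:\Omega\to S_m$ a function. We write $\widehat Z$ for the column with entries $\nu(\omega)^{1/2}\,(Z(\omega)\oplus Z(\omega)^t)$, where $t$ denotes the transpose. It is a Schatten class operator which depends linearly on $Z$, and
$$|\widehat Z|^2=\bE(Z^*Z)\oplus \bE(ZZ^*)^t .$$
The triangle inequality in $S_r$ gives $\|\widehat Z\|_m\le 2\max_\omega\|Z(\omega)\|_m$. Lust-Piquard's Khintchine inequality \cite{LP} provides a constant $\kappa_m$ such that
\begin{equation}\label{khin}
\Big(\bE_\varepsilon\Big\|\sum_\omega\varepsilon_\omega\,\nu(\omega)^{1/2}Z(\omega)\Big\|_m^2\Big)^{1/2}\le\kappa_m\|\widehat Z\|_m .
\end{equation}
Put $C_1=C_0\kappa_m$.

\begin{lemma}\label{pair}
Let $E,V,b$ be as in Definition {\rm \ref{defP}}. Suppose that $e\in M$ is a projection, and that $v$ and $a_\omega$ $(\omega\in\Omega)$ are unitaries with $a_\omega ev\in E$. Then for every $Z:\Omega\to V$,
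$$|\bE_\omega\, b(a_\omega ev,Z(\omega))|\le C_1\,\tau(e)^{1/2+\delta}\,\|\widehat Z\|_m .$$
\end{lemma}

\begin{proof}
Let $x_\varepsilon=\sum\varepsilon_\omega\nu(\omega)^{1/2}a_\omega ev$ and $z_\varepsilon=\sum\varepsilon_\omega\nu(\omega)^{1/2}Z(\omega)$. The left side is $|\bE_\varepsilon\, b(x_\varepsilon,z_\varepsilon)|$. The right support of $x_\varepsilon$ lies under $v^*ev$, and $\bE_\varepsilon\|x_\varepsilon\|_2^2=\tau(e)$. Now use (P1), the Cauchy--Schwarz inequality and \eqref{khin}.
\end{proof}

Below, $\lambda$ always denotes a finitely supported probability measure on the unitary group of $M$.

\begin{lemma}\label{stab}
Let $F$ be a finite set of unitaries containing $1$, and let $\eta>0$. There are a linear map $X_F:\Span F\to S_m$ and a sesquilinear form $\Gamma_F$ on $\Span F$ such that for $u,u'\in F$:
\begin{itemize}
\item[{\rm (1)}] $\|X_F(u)\|_m\le 1+\eta$ and $\big\||X_F(u)|^2-|X_F(1)|^2\big\|_r\le\eta$.
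\item[{\rm (2)}] $|\Gamma_F(u,u')|\le C_1(1+\eta)$, $|\Gamma_F(u,u)-\Gamma_F(1,1)|\le\eta$, and $|\Gamma_F(1,1)|\ge\frac12-\eta$.
\end{itemize}
Moreover, if $e$ is a projection with $ue\in\Span F$ for all $u$ in the support of $\lambda$, then
\begin{equation}\label{avF}
\Big|\int\Gamma_F(ue,ue)\,d\lambda(u)\Big|\le C_1\,\tau(e)^{1/2+\delta}\,\Big\|\int|X_F(ue)|^2\,d\lambda(u)\Big\|_r^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $k\ge1$. Let $E$ be the span of all products of $k$ elements of $F$, and choose $V$ and $b$ for $E$. We give $F^j$ the uniform probability, and use the same letter for a tuple in $F^j$ and for its product. For $0\le j\le k$ and $v\in F^j$ define
$$g_j(v)=\max\big\{|\bE_{w\in F^{k-j}}\,b(wv,Z(w))|\;:\;Z:F^{k-j}\to V,\ \|\widehat Z\|_m\le1\big\}.$$
The maximum is attained by reflexivity. By (P2), and by Lemma \ref{pair} with $e=1$, we have $\frac12\le g_j(v)\le C_1$. Since
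$$\sum_{j=0}^{k-1}\bE_{v\in F^j}\big[g_j(v)-\bE_{u\in F}\,g_{j+1}(uv)\big]=g_0-\bE\, g_k\le C_1,$$
there are $j<k$ and $v\in F^j$ such that the numbers $\gamma=g_j(v)$ and $\gamma_u=g_{j+1}(uv)$ satisfy
\begin{equation}\label{gap}
\gamma-\bE_u\gamma_u\le C_1/k .
\end{equation}
Fix these $j$ and $v$. From now on $w$ ranges over $F^{k-j-1}$, and $o(1)$ denotes a quantity tending to $0$ as $k\to\infty$ with $F$ fixed.

For each $u\in F$ choose $Z_u:F^{k-j-1}\to V$ with $\|\widehat Z_u\|_m=1$ and $\bE_w\,b(wuv,Z_u(w))=\gamma_u$. For $Z:F^{k-j-1}\times F\to V$ put
$$\Lambda(Z)=\bE_{w,u}\,b(wuv,Z(w,u)),$$
so that $|\Lambda(Z)|\le\gamma\|\widehat Z\|_m$. If $Z(w,u)=\gamma_uZ_u(w)$ then $|\widehat Z|^2=\bE_u\gamma_u^2|\widehat Z_u|^2$, so $\|\widehat Z\|_m^2\le\bE_u\gamma_u^2=\Lambda(Z)$. It follows that $\bE_u\gamma_u^2\le\gamma^2$. Together with \eqref{gap} this shows that the variance of $\gamma_u$ is $o(1)$, and that
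\begin{equation}\label{gam}
\gamma_u=\gamma+o(1),\qquad u\in F.
\end{equation}

Next take $Z^\sharp(w,u)=Z_u(w)$. Then $\|\widehat{Z^\sharp}\|_m\le1$ and $\Lambda(Z^\sharp)=\gamma(1-o(1))$. Hence
$$\big\|\bE_u|\widehat Z_u|^2\big\|_r=\|\widehat{Z^\sharp}\|_m^2=1-o(1).$$
The $|\widehat Z_u|^2$ are unit vectors in the uniformly convex space $S_r$, and there are $|F|$ of them. Therefore
\begin{equation}\label{mod}
\big\||\widehat Z_u|^2-|\widehat Z_1|^2\big\|_r=o(1),\qquad u\in F.
\end{equation}

We now make $Z^\sharp$ linear in $u$. Let $\Pi$ be the orthogonal projection of $\ell_2(F)$ onto the space of restrictions to $F$ of linear functionals on $\Span F$. Let $Z$ be obtained by applying $\Pi$ to $Z^\sharp$ in the variable $u$. Each $Z(w,\cdot)$ then extends to a linear map $\Span F\to V$, which we denote by the same symbol. The column $\widehat Z$ is $\widehat{Z^\sharp}$ multiplied on the left by an orthogonal projection, so $\|\widehat Z\|_m\le 1$. For fixed $w$ and $z$, the function $u\mapsto\overline{b(wuv,z)}$ lies in the range of $\Pi$. Thus $\Lambda(Z)=\Lambda(Z^\sharp)$, and so $\|\frac12(\widehat Z+\widehat{Z^\sharp})\|_m\ge1-o(1)$. Uniform convexity of $S_m$ gives $\|\widehat Z-\widehat{Z^\sharp}\|_m=o(1)$.

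For $x,y\in\Span F$ define
$$X_F(x)=\widehat{Z(\cdot,x)},\qquad \Gamma_F(x,y)=\bE_w\,b(wxv,Z(w,y)).$$
We regard $X_F$ as a map into $S_m$ by identifying the Hilbert spaces involved with $\ell_2$. For $u\in F$ we have
$$\|X_F(u)-\widehat Z_u\|_m\le|F|^{1/2}\|\widehat Z-\widehat{Z^\sharp}\|_m=o(1).$$
By Lemma \ref{pair}, $|\Gamma_F(u,u')|\le C_1\|X_F(u')\|_m$ and $\Gamma_F(u,u)=\gamma_u+o(1)$. So (1) and (2) follow from \eqref{mod} and \eqref{gam} when $k$ is large. Finally, \eqref{avF} is Lemma \ref{pair} for the product of the uniform measure on $F^{k-j-1}$ with $\lambda$, the unitaries $a_{(w,u)}=wu$, and the function $(w,u)\mapsto Z(w,ue)$.
\end{proof}

\begin{proposition}\label{const}
There are a QWEP von Neumann algebra $\cN$, a bounded linear map $X:M\to L_m(\cN)$, and a bounded sesquilinear form $\Gamma$ on $M$, such that
$$|X(u)|^2=|X(1)|^2,\qquad \Gamma(u,u)=\Gamma(1,1)\ne0$$
for all unitaries $u$, and such that \eqref{avF} holds with $X,\Gamma$ in place of $X_F,\Gamma_F$ for every projection $e$ and every $\lambda$.
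\end{proposition}

\begin{proof}
Apply Lemma \ref{stab} with $\eta=1/|F|$. Let $\cU$ be an ultrafilter on the set of all $F$ which refines the order filter for inclusion. Every contraction $x\in M$ is a linear combination of four unitaries with coefficients of modulus at most $1$. Hence $X_F(x)$ and $\Gamma_F(x,y)$ are defined for all large $F$, and are bounded there by fixed multiples of $\|x\|$ and $\|x\|\|y\|$. Let $X(x)$ be the class of $(X_F(x))$ in $(S_m)_{\cU}=L_m(\cN)$, and let $\Gamma=\lim_{\cU}\Gamma_F$. The assertions follow from the lemma and Raynaud's theorem.
\end{proof}

\section{Completely positive maps}\label{cp}

We need Goldstein's theorem on orthogonal forms \cite[Theorem 1.10]{Gol} (see also \cite{HL}). It says that if a bounded bilinear form $W$ on a C$^*$-algebra $A$ satisfies $W(x,y)=0$ whenever $x,y$ are selfadjoint and $xy=0$, then there are $\alpha,\beta\in A^*$ with $W(x,y)=\alpha(xy)+\beta(yx)$ for all $x,y\in A$.

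\begin{lemma}\label{gold}
Suppose that $M$ has {\rm (P)}, and let $\cN$ be as in Proposition {\rm \ref{const}}. There are a completely positive map $\Phi:M\to L_r(\cN)$ and a functional $\varphi\in M^*$, with $\varphi(1)\neq0$, such that for all projections $e\in M$,
\begin{equation}\label{key}
|\varphi(e)|\le C_1\,\tau(e)^{1/2+\delta}\,\|\Phi(e)\|_r^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the bounded sesquilinear map $G(x,y)=(X(x)^*X(y),\Gamma(x,y))$, with values in the reflexive space $L_r(\cN)\oplus\bC$. It satisfies $G(u,u)=G(1,1)$ for all unitaries $u$. Let $e,f$ be orthogonal projections and take $u=se+tf+(1-e-f)$ with $|s|=|t|=1$. The coefficient of $\bar st$ in $G(u,u)$ must vanish, so $G(e,f)=0$. By spectral approximation, $G(x,y)=0$ for selfadjoint $x,y$ with $xy=0$. Goldstein's theorem therefore gives, for each bounded functional $\ell$ on $L_r(\cN)\oplus\bC$, functionals $\alpha_\ell,\beta_\ell\in M^*$ with
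$$\ell(G(x,y))=\alpha_\ell(x^*y)+\beta_\ell(yx^*).$$

Let $z\mapsto z^\natural$ be the center valued trace. By Dixmier's approximation theorem, applied to finitely many elements at a time, there is a net $(\lambda_i)$ with $\int uzu^*\,d\lambda_i(u)\to z^\natural$ in norm for all $z\in M$. Put $G_i(x,y)=\int G(ux,uy)\,d\lambda_i(u)$. Then
$$\ell(G_i(x,y))\to\alpha_\ell(x^*y)+\beta_\ell((x^*y)^\natural).$$
Thus $G_i(x,y)$ converges weakly, and the limit depends only on $x^*y$. We write it as $(\Phi(x^*y),\varphi(x^*y))$. The maps $\Phi$ and $\varphi$ are bounded and linear, and $\varphi(1)=\Gamma(1,1)\ne0$.

For $x_1,\dots,x_n\in M$, the matrix $[\Phi(x_a^*x_b)]$ is a weak limit of averages of the positive matrices $[X(ux_a)^*X(ux_b)]$. So it is positive, and $\Phi$ is completely positive. By Mazur's theorem $(\Phi(e),\varphi(e))$ is a norm limit of convex combinations of the $G_i(e,e)$. Each such combination has the form $\int G(ue,ue)\,d\lambda(u)$, so \eqref{key} follows from Proposition \ref{const}.
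\end{proof}

\begin{lemma}\label{stine}
Suppose that $M$ has {\rm (P)}, and let $\varphi$ be as in Lemma {\rm \ref{gold}}. There are a QWEP von Neumann algebra $R$, a normal unital $*$-homomorphism $\pi:M\to R$, a positive $h\in L_r(R)$ of norm $1$, and a constant $C_2$, such that for all projections $e\in M$,
\begin{equation}\label{key2}
|\varphi(e)|\le C_2\,\tau(e)^{1/2+\delta}\,\|h^{1/2}\pi(e)h^{1/2}\|_r^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $h=\Phi(1)$, let $s$ be its support, and put $N=s\cN s$. An element of $L_r(\cN)$ between $0$ and $h$ is uniquely of the form $h^{1/2}zh^{1/2}$ with $z\in N$ and $0\le z\le s$, and the same is true for matrices. Hence $\Phi(x)=h^{1/2}\Theta(x)h^{1/2}$ for a unital completely positive $\Theta:M\to N$.

Represent $N$ on a Hilbert space, and let $\Theta=W^*\pi(\cdot)W$ be the minimal Stinespring dilation. By \cite[Theorem 1.3.1]{Arv} there is a normal unital representation $\rho:N'\to\pi(M)'$ with $\rho(y)W=Wy$ for $y\in N'$. The algebra $R=\rho(N')'$ is QWEP and contains $\pi(M)$ and $f=WW^*$, and $fRf=WNW^*$. Identifying $N$ with $fRf$, we have $h\in L_r(R)$ and $\Phi(x)=h^{1/2}\pi(x)h^{1/2}$.

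It remains to arrange normality. There is a central projection $c$ of $\pi(M)''$ such that $c\,\pi(\cdot)$ is normal and $(1-c)\pi(\cdot)$ is singular \cite[Theorem III.2.14]{Tak}. The positive functional $\psi(x)=\tr(h^r(1-c)\pi(x))$ is singular. So every nonzero projection of $M$ dominates a nonzero projection annihilated by $\psi$ \cite[Theorem III.3.8]{Tak}. Hence any projection $e$ is the supremum of an increasing net of projections $e_i$ with $\psi(e_i)=0$. For these we have $(1-c)\pi(e_i)h^{1/2}=0$, and so
$$\Phi(e_i)=h^{1/2}c\,\pi(e_i)h^{1/2}\le h^{1/2}c\,\pi(e)h^{1/2}.$$
Applying \eqref{key} to $e-e_i$ shows that $\varphi(e_i)\to\varphi(e)$. Applying it to $e_i$ and taking the limit, we see that \eqref{key} remains true with $\|\Phi(e)\|_r$ replaced by
$$\|h^{1/2}c\,\pi(e)h^{1/2}\|_r=\|\pi(e)\,chc\,\pi(e)\|_r=\|(chc)^{1/2}\pi(e)(chc)^{1/2}\|_r .$$
In particular $chc\neq0$, because $\varphi(1)\ne0$. Now replace $R$, $\pi$ and $h$ by $cRc$, $c\,\pi(\cdot)$ and $chc/\|chc\|_r$.
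\end{proof}

The proof of the next lemma follows Popa's arguments in \cite{Po1,Po2}.

\begin{lemma}\label{part}
Let $\pi:M\to R$ be a normal unital $*$-homomorphism into a QWEP von Neumann algebra, and suppose that no nonzero corner of $M$ is QWEP. For every $\zeta\in L_2(R)^+$ and $\eta>0$ there are projections $e_1,\dots,e_n\in M$ with sum $1$ such that $\sum_i\|\pi(e_i)\zeta\pi(e_i)\|_2^2<\eta$.
\end{lemma}

\begin{proof}
Let $e\in M$ be a projection. We first claim that if $\xi=\pi(e)\xi\pi(e)\in L_2(R)^+$ commutes with $\pi(eMe)$, then $\xi=0$. Otherwise the support $s$ of $\xi$ is nonzero and commutes with $\pi(eMe)$. The von Neumann algebra $s\pi(eMe)$ lies in the centralizer of the faithful normal functional $\tr(\xi^2\,\cdot)$ on $sRs$. By Takesaki's theorem it is the range of a conditional expectation on $sRs$, and so it is QWEP. But it is $*$-isomorphic to a nonzero direct summand of $eMe$, which contradicts the hypothesis.

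Now suppose that $a=\pi(e)\zeta\pi(e)\ne0$. Consider the closed convex hull of the vectors $\pi(u)a\pi(u)^*$, for $u$ unitary in $eMe$. Its unique element of least norm is positive and commutes with $\pi(eMe)$, so it is $0$. Hence there is a unitary $u\in eMe$ such that $a'=\pi(u)a\pi(u)^*$ satisfies $\langle a',a\rangle<\frac12\|a\|_2^2$. By norm approximation we may assume that $u$ has finite spectrum. Let $f_1,\dots,f_l$ be its spectral projections in $eMe$. The orthogonal projection $\xi\mapsto\sum_j\pi(f_j)\xi\pi(f_j)$ takes the same value at $a$ and at $a'$. Therefore
$$\sum_j\|\pi(f_j)\zeta\pi(f_j)\|_2^2\le\big\|\tfrac12(a+a')\big\|_2^2\le\tfrac34\|a\|_2^2 .$$
So every finite partition of $1$ has a refinement which multiplies the sum in the statement by at most $\frac34$. Iterating proves the lemma.
\end{proof}

\begin{theorem}\label{corner}
If $(M,\tau)$ has property {\rm (P)} then some nonzero corner of $M$ is QWEP.
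\end{theorem}

\begin{proof}
Suppose not. Take $\varphi,\pi,h$ as in Lemma \ref{stine}, and put $\zeta=h^{r/2}$ and $\theta=\min\{1,2/r\}$. For a contraction $y\in R$ we have
\begin{equation}\label{kos}
\|h^{1/2}yh^{1/2}\|_r\le\|\zeta^{1/2}y\zeta^{1/2}\|_2^{\theta}.
\end{equation}
This is H\"older's inequality if $r\le2$. If $r>2$ it is the interpolation inequality between $L_2$ and $L_\infty$ for Kosaki's symmetric embedding \cite{Kos}, applied in the corner which supports $h$.

Fix $t\in(0,1)$ and $\eta>0$, and choose $e_1,\dots,e_n$ by Lemma \ref{part}. Let $\chi_i$ be independent $\{0,1\}$-valued random variables of mean $t$. Consider the random projection $e=\sum_i\chi_ie_i$ and the random contraction $y=\pi(e)-t1=\sum_i(\chi_i-t)\pi(e_i)$. By independence,
$$\bE\|\zeta^{1/2}y\zeta^{1/2}\|_2^2=t(1-t)\sum_i\|\zeta^{1/2}\pi(e_i)\zeta^{1/2}\|_2^2=t(1-t)\sum_i\|\pi(e_i)\zeta\pi(e_i)\|_2^2<\eta .$$
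By \eqref{kos},
$$\|h^{1/2}\pi(e)h^{1/2}\|_r^{1/2}\le t^{1/2}+\|\zeta^{1/2}y\zeta^{1/2}\|_2^{\theta/2}.$$
We have $\bE\varphi(e)=t\varphi(1)$ and $\bE\tau(e)=t$. Since $\frac12+\delta\le1$, inequality \eqref{key2} and Jensen's inequality give
$$t\,|\varphi(1)|\le C_2\big(t^{1/2}\,\bE\,\tau(e)^{1/2+\delta}+\eta^{\theta/4}\big)\le C_2\big(t^{1+\delta}+\eta^{\theta/4}\big).$$
Let $\eta\to0$, divide by $t$, and let $t\to0$. We obtain $\varphi(1)=0$, a contradiction.
\end{proof}

\section{Change of density}\label{dens}

The arguments above used uniform convexity, which $S_q$ lacks for $q\le1$. Here we move from such an $S_q$ to $S_{4/3}$. Fix $0<q\le1$, and define $t$ and $\beta$ by
$$\frac1t=\frac1q-\frac12,\qquad \beta=\frac t4\in(0,\tfrac12].$$
For a positive invertible matrix $D$ put $J_D(y)=Dy+yD$. We call $D$ a \emph{density} if also $\|D\|_t=1$. In this section $c,c',\dots$ are constants depending only on $q$, and in particular not on the size of the matrices.

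We quote two results. The first is the Khintchine inequality of \cite{LPP} for $q=1$ and of \cite{PR} for $q<1$: any matrices $y_1,\dots,y_n$ can be written as $y_k=a_k+b_k$ with
\begin{equation}\label{khin2}
\Big\|\Big(\sum a_k^*a_k\Big)^{1/2}\Big\|_q+\Big\|\Big(\sum b_kb_k^*\Big)^{1/2}\Big\|_q\le c\,\Big(\bE\Big\|\sum\varepsilon_ky_k\Big\|_q^2\Big)^{1/2}.
\end{equation}
The second is a case of the H\"older type inequality of Pisier and Ricard \cite[Theorem 2.1]{PR}. There is $\sigma\in(0,1)$, depending only on $q$, such that for every density $D$ and every matrix $y$,
\begin{equation}\label{pr}
\|J_{D^\beta}(y)\|_{4/3}\le c\,\|J_D(y)\|_q^{\sigma}\,\|y\|_2^{1-\sigma}.
\end{equation}

The next two lemmas are variants of arguments in \cite{PR}. We prove them in the form that we need.

\begin{lemma}\label{den}
For any $d\times d$ matrices $y_1,\dots,y_n$ there is a density $D$ with
$$\sum_k\|J_D^{-1}(y_k)\|_2^2\le c'\,\bE\Big\|\sum_k\varepsilon_ky_k\Big\|_q^2 .$$
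Consequently $S_q$ has cotype $2$.
\end{lemma}

\begin{proof}
We may assume that the expectation is $1$. By \eqref{khin2} we have $y_k=a_k+b_k$ with $\sum a_k^*a_k\le A^2$ and $\sum b_kb_k^*\le B^2$, where $A,B$ are positive and invertible and $\|A\|_q,\|B\|_q\le 2c$. Put $D_0=(A^{2-q}+B^{2-q})^{1/2}$. Since $t/2=q/(2-q)$, the number $\|D_0\|_t$ is bounded in terms of $q$. Computing in an eigenbasis of $D_0$, and using $D_0^{-2}\le A^{q-2}$, we get
$$\sum_k\|J_{D_0}^{-1}(a_k)\|_2^2\le\sum_k\|a_kD_0^{-1}\|_2^2\le\tr(A^2D_0^{-2})\le\tr(A^q).$$
The same holds for the $b_k$ and $B$. So $D=D_0/\|D_0\|_t$ works. The last assertion follows because $\|y\|_q\le c''\|J_D^{-1}(y)\|_2$ by H\"older's inequality.
\end{proof}

\begin{lemma}\label{change}
Let $E$ be a finite dimensional Hilbert space, and let $T$ be a linear map from $E$ into the $d\times d$ matrices with $\|Tx\|_q\le C\|x\|$. There is a linear map $\widetilde T:E\to S_{4/3}$ with
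$$c_1\|Tx\|_q\le\|\widetilde Tx\|_{4/3}\le c_2\,\|Tx\|_q^{\sigma}\,(C\|x\|)^{1-\sigma},\qquad x\in E,$$
where $c_1,c_2>0$ depend only on $q$.
\end{lemma}

\begin{proof}
For a density $D$ put $Q_D(x)=\|J_D^{-1}(Tx)\|_2^2$. We claim that the convex hull of these Hermitian forms meets the open convex set of Hermitian forms $Q$ with $Q(x)<2c'C^2\|x\|^2$ for all $x\ne0$. If it does not, there is a nonzero separating functional. This functional is nonnegative on positive forms, so it is $Q\mapsto\sum_kQ(x_k)$ for some $x_k\in E$, not all zero. Then $\sum_kQ_D(x_k)\ge2c'C^2\sum_k\|x_k\|^2$ for all $D$. This contradicts Lemma \ref{den}, since $\bE\|T(\sum\varepsilon_kx_k)\|_q^2\le C^2\sum\|x_k\|^2$.

Let $\sum_i\mu_iQ_{D_i}$, with all $\mu_i>0$, be a convex combination as in the claim. Put
$$T'=\bigoplus_i\mu_i^{1/q}\,T,\qquad D=\bigoplus_i\mu_i^{1/t}D_i,\qquad Y=\bigoplus_i\mu_i^{1/2}J_{D_i}^{-1}\circ T .$$
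Then $D$ is a density, $T'=J_D\circ Y$, $\|T'x\|_q=\|Tx\|_q$, and $\|Yx\|_2^2\le2c'C^2\|x\|^2$. Define $\widetilde T=J_{D^{1-\beta}}^{-1}\circ T'$. The lower estimate follows from H\"older's inequality, because $\frac{1-\beta}t+\frac34=\frac1q$.

Let $(d_i)$ be the eigenvalues of $D$. In an eigenbasis, $\widetilde Tx$ is obtained from $J_{D^\beta}(Yx)$ by the Schur multiplier
$$\frac{d_i+d_j}{(d_i^\beta+d_j^\beta)(d_i^{1-\beta}+d_j^{1-\beta})}=f(\log d_i-\log d_j),\qquad f(s)=\frac12\Big(1+\tanh\frac{\beta s}2\,\tanh\frac{(1-\beta)s}2\Big).$$
Since $1-f$ is a Schwartz function, $f$ is the Fourier transform of a finite measure depending only on $\beta$. The multiplier is the integral against this measure of the isometries $y\mapsto D^{is}yD^{-is}$. Its norm on $S_{4/3}$ is therefore bounded in terms of $q$, and the upper estimate follows from \eqref{pr}.
\end{proof}

\section{Finite representability}\label{fr}

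The following fact is essentially known (compare \cite{EJR,Oz} for $p=1$). We include a proof which covers every exponent.

\begin{lemma}\label{expec}
Let $M,N$ be von Neumann algebras and let $0<p<\infty$. Suppose that there is a normal $*$-homomorphism $j:M\to N^{**}$, not necessarily unital, which has a normal contractive left inverse. Then $L_p(M)$ is finitely representable in $L_p(N)$. This applies if $M\subseteq N$ is the range of a conditional expectation, normal or not. It also applies if $M$ is QWEP and $N=B(H)$ for a suitable $H$.
\end{lemma}

\begin{proof}
By local reflexivity there is an ultrafilter $\cU$ for which the weak* limit map $\kappa:(N_*)_{\cU}\to N^*$ has an isometric right inverse $\iota$. Let $\cN$ be the dual of $(N_*)_{\cU}$. The map $\kappa^*:N^{**}\to\cN$ is the normal extension of the diagonal embedding of $N$, so it is a $*$-homomorphism. It has the normal contractive left inverse $\iota^*$.

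By Tomiyama's theorem, the copy $\kappa^*j(M)$ of $M$ is therefore the range of a normal conditional expectation on a corner of $\cN$. The support of this expectation commutes with its range. Compressing to the support, we realize $M$ as the range of a faithful normal conditional expectation on a corner of $\cN$. Such an expectation gives an isometric inclusion of $L_p$ spaces (see \cite[Section 2]{JX}). So $L_p(M)$ embeds isometrically in $L_p(\cN)=L_p(N)_{\cU}$, which is finitely representable in $L_p(N)$.

For the last two statements, recall that $M$ is a direct summand of $M^{**}$. Given a conditional expectation $N\to M$, take its second adjoint. If $M$ is a quotient of a C$^*$-algebra $A\subseteq B(H)$ with the weak expectation property, then $M$ is a direct summand of $A^{**}$. The weak expectation $B(H)\to A^{**}$ extends to a normal contractive left inverse of the inclusion $A^{**}\subseteq B(H)^{**}$.
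\end{proof}

\begin{theorem}\label{main}
For a complex von Neumann algebra $M$ the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] $M$ is QWEP.
\item[{\rm (ii)}] $L_p(M)$ is finitely representable in $S_p$ for all $0<p<\infty$.
\item[{\rm (iii)}] $M_*$ is crudely finitely representable in $S_1$.
\item[{\rm (iv)}] There are $p,q\in(0,\infty)$, with $p\ne2$, such that $L_p(M)$ is crudely finitely representable in $S_q$.
\item[{\rm (v)}] There are $p,q\in(1,\infty)$, with $p\ne2$, and a constant $C$, such that every finite dimensional subspace of $L_p(M)$ is $C$-isomorphic to a quotient of a closed subspace of $S_q$.
\item[{\rm (vi)}] There is a bounded linear surjection $B(H)\to M$ for some Hilbert space $H$.
\end{itemize}
In {\rm (iii)}, {\rm (iv)} and {\rm (vi)} it is enough that the maps be real linear.
\end{theorem}

\begin{proof}
Lemma \ref{expec} shows that (i) implies (ii). Clearly (ii) implies (iii) and (v), and (iii) implies (iv). That (i) implies (vi) is part of Kirchberg's theorem \cite[Corollary 5.3]{Oz}. If (vi) holds then $M_*$ embeds isomorphically in $B(H)^*$, which gives (iii) by local reflexivity. This last argument works for real linear maps too.

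Suppose that $T$ is a real linear map from a complex subspace of $L_p(M)$ into $S_q$. Then
$$T_1x=Tx-iT(ix),\qquad T_2x=\overline{Tx+iT(ix)}$$
are complex linear, where the bar denotes entrywise conjugation, and $2Tx=T_1x+\overline{T_2x}$. So the distortion of $T_1\oplus T_2$ is at most a constant depending on $q$ times that of $T$. This proves the final assertion.

It remains to prove that each of (iv) and (v) implies (i). Fix $p$ and $q$. Both conditions pass from $M$ to any von Neumann algebra whose $L_p$ space is finitely representable in $L_p(M)$, and in particular to corners.

If $q\ge2$ then quotients of subspaces of $S_q$ have type $2$. If $1<q\le2$ they are subspaces of duals of type $2$ spaces, and so have cotype $2$. If $q\le1$ then $S_q$ has cotype $2$ by Lemma \ref{den}. If $M$ is infinite dimensional then $L_p(M)$ contains $\ell_p^n$ isometrically for all $n$. So when $p<2\le q$ or $q\le2<p$ the algebra $M$ is finite dimensional, and (i) holds. We may thus assume that $p$ and $q$ are both greater than $2$ or both less than $2$.

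\smallskip
\emph{Step 1: if $M$ has a faithful normal tracial state then it has property} (P). Let $E\subseteq M$ be finite dimensional. We may enlarge it so that $E=E^*$. The constants below do not depend on $E$. Note that the exponent $\delta$ in (P1) may always be decreased.

Suppose that $p,q>2$. Either hypothesis gives a closed subspace $V\subseteq S_q$ and a linear map $Q:V\to E$ with $\|Qz\|_p\le C\|z\|_q$, such that each $x\in E$ has a preimage of norm at most $\|x\|_p$. Take $m=q$ and $b(x,z)=\tau(x^*Qz)$. Then (P2) is clear. By H\"older's inequality and \eqref{hold}, (P1) holds with $\delta=\frac12-\frac1p$.

Suppose that $p<2$ and $1<q<2$, and let $m$ be the conjugate exponent of $q$. A quotient of a subspace of $S_q$ is a subspace of a quotient of $S_q$. So either hypothesis gives a closed subspace $V\subseteq S_m$ and a linear map $T:E\to V^*$ with $\|x\|_p\le\|Tx\|\le C\|x\|_p$. Take $b(x,z)=T(x^*)(z)$. Then (P2) holds since $V$ is reflexive, and (P1) follows from \eqref{hold}.

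Finally suppose that $p<2$ and $q\le1$, so that we are assuming (iv). Choose $T:E\to S_q$ with $\|x\|_p\le\|Tx\|_q\le C\|x\|_p$. After compressing to a large finite corner and doubling $T$ and $C$, we may assume that $T$ takes values in the $d\times d$ matrices. Give $E$ the norm $\|\cdot\|_2$ and apply Lemma \ref{change}. We get $\|\widetilde Tu\|_{4/3}\ge c_1$ for unitaries $u\in E$, and by \eqref{hold},
$$\|\widetilde Tx\|_{4/3}\le c_2\,C\,\rk(x)^{\sigma(1/p-1/2)}\,\|x\|_2 .$$
So we may take $m=4$, $V=S_4$ and $b(x,z)=c_1^{-1}\tr((\widetilde Tx)^*z)$.

\smallskip
\emph{Step 2: if $M$ is semifinite then it is QWEP.} Let $z$ be the sum of a maximal orthogonal family of nonzero central projections $z_i$ with $Mz_i$ QWEP. Then $Mz$ is QWEP. If $z\neq1$, choose a nonzero projection $e\le1-z$ of finite trace. By Step 1 and Theorem \ref{corner} applied to $eMe$, there is a nonzero projection $f\le e$ with $fMf$ QWEP. Let $z'$ be the central support of $f$. Then $M'z'\cong M'f=(fMf)'$ is QWEP, and so is its commutant $Mz'$. This contradicts maximality.

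\smallskip
\emph{Step 3: the general case.} By Step 2 we may assume that $M$ is of type III. Then $M\cong M\bar\otimes B(L_2(\bR))$. Let $\widetilde M$ be the crossed product of $M$ by a modular automorphism group. It is semifinite, and it is the fixed point algebra of an action of $\bR$ on $M\bar\otimes B(L_2(\bR))$ (see \cite[Chapters X and XII]{Tak}). Averaging this action with an invariant mean gives a conditional expectation onto $\widetilde M$. By Lemma \ref{expec}, $\widetilde M$ satisfies the same hypothesis as $M$, so it is QWEP by Step 2. Finally, $M$ is the fixed point algebra of the dual action of $\bR$ on $\widetilde M$. It is therefore the range of a conditional expectation on $\widetilde M$, and so it is QWEP.
\end{proof}

\section{The real case and the Kirchberg conjectures}\label{rk}

We write $M_c$ for the complexification of a real von Neumann algebra $M$, and $S_1^{\bR}$ for the trace class of real $\ell_2$. Real QWEP is defined as in \cite{BR}. By \cite[Corollary 12.2]{BR}, a real C$^*$-algebra is real QWEP if and only if its complexification is QWEP, and if and only if its bidual is real QWEP. As real Banach spaces, $S_1\cong S_1^{\bR}\oplus S_1^{\bR}\cong S_1^{\bR}$.

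\begin{theorem}\label{real}
For a real von Neumann algebra $M$ the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] $M$ is real QWEP.
\item[{\rm (ii)}] $M_*$ is completely finitely representable in $S_1^{\bR}$.
\item[{\rm (iii)}] $M_*$ is finitely representable in $S_1^{\bR}$.
\item[{\rm (iv)}] $M_*$ is crudely finitely representable in $S_1^{\bR}$.
\item[{\rm (v)}] $M$ is isometric to a Banach space quotient of $B(H)$ for a real Hilbert space $H$.
\item[{\rm (vi)}] There is a bounded linear surjection $B(H)\to M$ for a real Hilbert space $H$.
\end{itemize}
\end{theorem}

\begin{proof}
By \cite[Theorem 12.3]{BR}, (i) implies (ii) and (v). The implications (ii) $\Rightarrow$ (iii) $\Rightarrow$ (iv) and (v) $\Rightarrow$ (vi) are trivial. Taking adjoints and using local reflexivity shows that (vi) implies (iv).

Assume (iv). As a real Banach space, $(M_c)_*$ is isomorphic to $M_*\oplus M_*$. So it is crudely finitely representable in $S_1$ by real linear maps. By Theorem \ref{main}, $M_c$ is QWEP, which gives (i).
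\end{proof}

\begin{corollary}\label{inv}
Let $A$ and $B$ be C$^*$-algebras, each of which may be real or complex, and suppose that $A$ is QWEP. If $B^*$ is crudely finitely representable in $A^*$ as a real Banach space, then $B$ is QWEP. In particular this holds if there is a bounded real linear surjection $A\to B$. Thus QWEP depends only on the isomorphism class of the underlying real Banach space.
\end{corollary}

\begin{proof}
The real and complex duals of a complex Banach space are isometric as real spaces. Since $A^{**}$ is QWEP, $A^*$ is crudely finitely representable in $S_1^{\bR}$, and hence so is $B^*$. By Theorem \ref{main} or Theorem \ref{real}, $B^{**}$ is QWEP, and so $B$ is. The adjoint of a bounded surjection is an isomorphic embedding, which gives the remaining assertions.
\end{proof}

We can now add some purely isomorphic statements to the list of real Kirchberg conjectures in \cite[Theorem 12.1]{BR}.

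\begin{corollary}\label{conj}
Each of the following statements, read over $\bR$ or over $\bC$, is equivalent to the Kirchberg conjectures, and hence is false:
\begin{itemize}
\item[{\rm (1)}] The dual of every C$^*$-algebra is crudely finitely representable in the trace class.
\item[{\rm (2)}] Every von Neumann algebra is a bounded linear image of some $B(H)$.
\end{itemize}
Indeed there is a complex $\mathrm{II}_1$ factor $M$ with separable predual which is not a bounded real linear image of any $B(H)$, and such that $L_p(M)$ is not crudely finitely representable in $S_q$ for any $p,q\in(0,\infty)$ with $p\neq2$.
\end{corollary}

\begin{proof}
By Theorems \ref{main} and \ref{real}, each statement says that all von Neumann algebras over the given field are QWEP. This is a form of the Kirchberg conjectures, by \cite{Kir} and \cite[Theorem 12.1]{BR}. By \cite{MIP} there is a $\mathrm{II}_1$ factor with separable predual which does not embed in an ultrapower of the hyperfinite $\mathrm{II}_1$ factor. It is not QWEP by \cite{Kir}, so Theorem \ref{main} applies.
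\end{proof}

{\bf Remark.} Our argument is qualitative. It shows that when $M$ is not QWEP, the distortion needed to embed the $n$-dimensional subspaces of $M_*$ in $S_1$ tends to infinity with $n$. It gives no rate of growth.

\begin{thebibliography}{99}

\bibitem{Arv} W. B. Arveson, \emph{Subalgebras of C$^*$-algebras}, Acta Math. {\bf 123} (1969), 141--224.

\bibitem{BR} D. P. Blecher and T. B. Russell, \emph{Real operator systems}, arXiv:2502.12126, revision of September 2025.

\bibitem{EJR} E. G. Effros, M. Junge and Z.-J. Ruan, \emph{Integral mappings and the principle of local reflexivity for noncommutative $L^1$-spaces}, Ann. of Math. {\bf 151} (2000), 59--92.

\bibitem{GHZ} C. Gao, J. Huang and Y. Zhu, \emph{Isomorphic embeddings and subspaces of noncommutative $L_p$-spaces}, preprint (2026), arXiv:2611.40414.

\bibitem{Gol} S. Goldstein, \emph{Stationarity of operator algebras}, J. Funct. Anal. {\bf 118} (1993), 275--308.

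\bibitem{HL} U. Haagerup and N. J. Laustsen, \emph{Weak amenability of C$^*$-algebras and a theorem of Goldstein}, in Banach algebras '97, de Gruyter, 1998, 223--243.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{MIP$^*$=RE}, arXiv:2001.04383.

\bibitem{JX} M. Junge and Q. Xu, \emph{Noncommutative Burkholder/Rosenthal inequalities}, Ann. Probab. {\bf 31} (2003), 948--995.

\bibitem{Kir} E. Kirchberg, \emph{On non-semisplit extensions, tensor products and exactness of group C$^*$-algebras}, Invent. Math. {\bf 112} (1993), 449--489.

\bibitem{Kos} H. Kosaki, \emph{Applications of the complex interpolation method to a von Neumann algebra: non-commutative $L^p$-spaces}, J. Funct. Anal. {\bf 56} (1984), 29--78.

\bibitem{LP} F. Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris S\'er. I {\bf 303} (1986), 289--292.

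\bibitem{LPP} F. Lust-Piquard and G. Pisier, \emph{Non commutative Khintchine and Paley inequalities}, Ark. Mat. {\bf 29} (1991), 241--260.

\bibitem{Oz} N. Ozawa, \emph{About the QWEP conjecture}, Internat. J. Math. {\bf 15} (2004), 501--530.

\bibitem{P} G. Pisier, \emph{Tensor products of C$^*$-algebras and operator spaces: the Connes--Kirchberg problem}, Cambridge University Press, 2020.

\bibitem{PR} G. Pisier and \'E. Ricard, \emph{The non-commutative Khintchine inequalities for $0<p<1$}, J. Inst. Math. Jussieu {\bf 16} (2017), 1103--1123; arXiv:1412.0222.

\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, in Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003, 1459--1517.

\bibitem{Po1} S. Popa, \emph{On a problem of R. V. Kadison on maximal abelian $*$-subalgebras in factors}, Invent. Math. {\bf 65} (1981), 269--281.

\bibitem{Po2} S. Popa, \emph{Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. {\bf 165} (2006), 369--408.

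\bibitem{Ray} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$ spaces}, J. Operator Theory {\bf 48} (2002), 41--68.

\bibitem{RX} Y. Raynaud and Q. Xu, \emph{On subspaces of non-commutative $L_p$-spaces}, J. Funct. Anal. {\bf 203} (2003), 149--196.

\bibitem{Tak} M. Takesaki, \emph{Theory of operator algebras I, II}, Springer, 2002 and 2003.

\end{thebibliography}

\end{document}
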